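\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\sA}{\mathcal A}\newcommand{\sB}{\mathcal B}
\newcommand{\sD}{\mathcal D}\newcommand{\sE}{\mathcal E}
\newcommand{\sF}{\mathcal F}\newcommand{\sH}{\mathcal H}
\newcommand{\sL}{\mathcal L}\newcommand{\sM}{\mathcal M}
\newcommand{\sN}{\mathcal N}\newcommand{\sO}{\mathcal O}
\newcommand{\sP}{\mathcal P}\newcommand{\sY}{\mathcal Y}
\newcommand{\ba}{\mathbf a}
\newcommand{\sEnd}{\mathcal{E}nd}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\dv}{div}

\begin{document}

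\title[K-stability of moduli spaces of vector bundles]{Frobenius direct images and K-stability of moduli spaces of vector bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be a smooth complex projective curve of genus $g$, and let $SU_C(r,L)$ be the moduli space of semistable bundles of rank $r\ge3$ and determinant $L$. We prove that, once $g$ exceeds a bound depending only on $r$, this Fano variety is K-stable for every $C$ and every $L$. The proof rests on a decomposition of a Frobenius direct image on the moduli stack of parabolic bundles in characteristic $p$.
\end{abstract}
\keywords{Frobenius morphism, K-stability, Moduli spaces, Parabolic bundles}
\subjclass{14H60, 14D20, 14J45, 32Q20}
\maketitle

\section{Introduction}

A smooth projective variety $Y$ in characteristic $p>0$ is $F$-split when the trace $\Tr:F_*\omega_Y^{1-p}\to\sO_Y$ is nonzero on global sections. For moduli spaces of parabolic bundles on a generic curve, this was proved by Mehta--Ramadas \cite{MR} in rank two and by Sun--Zhou \cite{SZ} in rank $r<p/3$. The trace also makes the bundle $F_*\omega_Y^{(1-p)/2}$ self-dual. In this article we describe a generic twist of that bundle, on an arbitrary curve, and apply the description to a problem in characteristic zero.

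The moduli space $X=SU_C(r,L)$ of semistable bundles of rank $r$ and determinant $L$ on a complex curve is a Fano variety \cite{DN}. Its K-stability is one of the open problems listed by Xu--Zhuang \cite{XZ}. For $g=r=2$ it is $\mathbb P^3$ or an intersection of two quadrics, and has a K\"ahler--Einstein metric \cite{AGP}. Rank two is the subject of \cite{Ke} and of the recent preprint \cite{R2}. We treat all higher ranks, with no genericity assumption on the curve.

\begin{thm}\label{main}
For every $r\ge3$ there is an integer $g_0(r)$ such that $SU_C(r,L)$ is K-stable for every smooth complex projective curve $C$ of genus $g\ge g_0(r)$ and every line bundle $L$ on $C$.
\end{thm}

The Yau--Tian--Donaldson correspondence \cite{CDS,Ti,LXZ} then gives the following.

\begin{cor}
For $g\ge g_0(r)$, every $SU_C(r,L)$ has a (possibly singular) K\"ahler--Einstein metric. When $r$ and $\deg L$ are coprime, it is a K\"ahler--Einstein manifold.
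\end{cor}

Our proof does not produce a value of $g_0(r)$, and the problem for smaller genus is not settled here. What we prove is an inequality. The group $\Gamma$ of $r$-torsion line bundles acts on $X$. Write $-K_X=2r\sL$. For a prime divisor $D$ over $X$ with valuation $v$, let $A_X(v)$ be its log discrepancy and put
$$S(v)=\frac1{\vol(\sL)}\int_0^\infty\vol(\sL-tD)\,dt.$$

\begin{thm}\label{ineq}
Fix $r\ge3$ and $\epsilon>0$. If $g$ is large enough, then for all $C$ and $L$, every $\Gamma$-invariant divisorial valuation $v$ on $X$ satisfies
$$A_X(v)\ge(2r+2-\epsilon)\,S(v).$$
\end{thm}

K-stability requires only $A_X(v)>2rS(v)$, see Theorem \ref{zhuang}.

We now state the result in characteristic $p$. Let $C$ be a curve of genus $g\ge3$ over an algebraically closed field $k$, and let $I\subset C$ be a nonempty finite set. Let $\sY$ be the stack of bundles $E$ of rank $r$ and determinant $L$ with complete flags at $I$. A divisor $\ba=\sum a_iy_i$ on $C\setminus I$, with distinct $y_i$ and $0<a_i<r$, defines the bundle
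$$\sE_\ba=\bigotimes_i\textstyle\bigwedge^{a_i}E_{y_i}$$
on $\sY$. The \emph{type} of $\ba$ is $m=(m_1,\dots,m_{r-1})$, where $m_a=\#\{i:a_i=a\}$. Put $|m|=\sum m_a$. Let $M$ be a multiple of $r$, let $K$ be the algebraic closure of $k(C^M)$, and let $z=z_1+\dots+z_M$ be the generic divisor on $C_K$. On $\sY_K$ we consider
\begin{equation}\label{defF}
\sF=F_*\bigl(\omega_\sY^{(1-p)/2}\otimes\sE_z\bigr).
\end{equation}

\begin{thm}\label{dec}
Let $r\ge3$ and $p>r^2$.
\begin{itemize}
\item[(1)] $\sF$ is the vector bundle associated with a representation of ${\rm SL}_r(\sO_Z)$, for a finite subscheme $Z\subset C_K\setminus I$. The central characters at the points of $Z$ give a decomposition $\sF=\bigoplus_\ba\sF_\ba$.
\item[(2)] For each $m_0$ there is $c=c(r,g,|I|,m_0)$ with the following property. Suppose that $M\ge cp$, that $\sF_\ba\ne0$, and that $\ba$ has type $m$ with $|m|\le m_0$. Then $y=(y_i)$ is a generic point of $C^{|m|}$ over $k$. Moreover $\sF_\ba={\rm pr}_{\sY*}(\sE\otimes P)$, where $\sE$ is the family of the bundles $\sE_\ba$ of type $m$ on $\sY_K\times C_K^{|m|}$ and $P$ is a sheaf of finite length supported at $y$.
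\end{itemize}
\end{thm}

Let us indicate how this gives Theorem \ref{ineq}. If two sections pair nontrivially under the trace, the sum of their orders along $v$ is at most $(p-1)A_X(v)$. A perfect pairing therefore bounds the mean order of vanishing. We tensor $\sF$ and its dual with a line bundle of level one. Each $\sE_\ba$ then contributes one irreducible representation of the Heisenberg group of $\Gamma$, and the genericity of $y$ yields a perfect pairing on the multiplicity spaces. These sections have level about $(r+1)p$ rather than $rp$, which explains the constant $2r+2$.

The resulting bound concerns a moduli space of parabolic bundles, and it remains to remove the flags. Theorem \ref{dec} is used a second time for this. The number of points in a typical summand $\sF_\ba$ fluctuates by about $\sqrt g$. We may therefore move $o(\sqrt g)$ of these points onto $I$ at almost no cost. This makes the parabolic weights perform a random walk, and shows that adding flags cannot appreciably lower the mean order of vanishing.

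The duality defined by the trace was used by Pande \cite{Pa} to study a Frobenius analogue of Tian's invariant. The operators in the proof of Theorem \ref{dec} are analogues of the Hecke operators on half-densities of \cite{EFK}, with the Cartier operator in place of integration. Their relation to Miura opers follows the pattern of \cite{BD,Fr}. Related opers in characteristic $p$ are studied in \cite{Ho,JP,Wa}.

The article is arranged as follows. Section 2 contains preliminaries. In Section 3 we prove Theorems \ref{main} and \ref{ineq}, granting Theorem \ref{dec} and a comparison result, Theorem \ref{comp}. The latter is proved in Section 4. Theorem \ref{dec} is proved in Section 5, independently of Sections 3 and 4.

\section{Preliminaries and lifting of valuations}

We assume $r\ge3$ and $g\ge3$ throughout.

\begin{thm}[Corollary 4.14 of \cite{Zh}]\label{zhuang}
Let a finite group act on a klt Fano variety $X$. Suppose that
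$$A_X(D)>\frac1{\vol(-K_X)}\int_0^\infty\vol(-K_X-tD)\,dt$$
for every invariant prime divisor $D$ over $X$. Then $X$ is K-polystable.
\end{thm}

The automorphism group of $SU_C(r,L)$ is finite \cite{KP}, so Theorem \ref{ineq} implies Theorem \ref{main}.

A complete flag at $x$ is the same as a chain of lattices $E^i\subset E^{i+1}$ with $E^0=E$ and $E^{i+r}=E^i(x)$. Forgetting the lattices with a given index $i\in\mathbb Z/r$ defines a $\mathbb P^1$-bundle $\pi_{x,i}$ with total space $\sY$. The line bundles on $\sY$ are the $L_\lambda$, where $\lambda$ consists of a level $\ell\in\mathbb Z$ and a weight $\lambda_x$ of ${\rm SL}_r$ for each $x\in I$. They are determined by their degrees on the fibers of the $\pi_{x,i}$ (see \cite{LS,Fa,He}). The bundle $\sL$ has level one and weights zero.

We call $\lambda$ \emph{dominant} if all these degrees are nonnegative. Otherwise $L_\lambda\otimes\sE_\ba$ has no sections. We write $\rho$ for the class with all degrees equal to one. It has level $r$, and $\omega_\sY^{-1}=L_{2\rho}$. A bundle is \emph{neutral} if the scalars $\mu_r$ act trivially on it.

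For a weight $t$ of ${\rm SL}_r$ of level $\ell$, put
$$d(t)=\prod_{\alpha>0}\frac{\sin(\pi\langle t+\rho,\alpha\rangle/(\ell+r))}{\sin(\pi\langle\rho,\alpha\rangle/(\ell+r))}.$$
Let $d_a$ be its value at the $a$th fundamental weight, and put $d(\lambda)=\prod_xd(\lambda_x)$. Over $\mathbb C$, let $V(\lambda;m)={\rm H}^0(\sY,L_\lambda\otimes\sE_\ba)$ for a very general $\ba$ of type $m$.

\begin{lem}\label{ver}
Let $\lambda$ be dominant of level $\ell\ge1$, and let $L_\lambda\otimes\sE_\ba$ be neutral. Then
\begin{equation}\label{verl}
\dim V(\lambda;m)=c_{g,\ell}\;d(\lambda)\prod_ad_a^{m_a}\cdot\bigl(1+O(2^{-g})\bigr),
\end{equation}
with an implied constant depending only on $r$. If $m_a>0$, then
\begin{equation}\label{pieri}
\dim V(\lambda;m)=\sum_\varepsilon\dim V(\lambda+\varepsilon;m-e_a),
\end{equation}
where $\varepsilon$ runs over the weights of $\bigwedge^a$ placed at a chosen $x\in I$. If $\ell=1$, then $\dim V(\lambda;m)=r^g$.
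\end{lem}

\begin{proof}
These are consequences of the Verlinde formula and the fusion rules \cite{Be,LS}. For \eqref{verl}, the terms of the formula are indexed by the weights $t$ of level $\ell$. The $r$ vertices of the alcove give equal terms. Any other term is at most $d(t)^{2-2g}$ times as large in absolute value, and has $d(t)\ge\sqrt2$. Finally $\sum_td(t)^{-2}$ is bounded independently of $\ell$.
\end{proof}

\begin{lem}\label{gen}
Let $E$ be semistable, and let $\eta$ be a general line bundle of a degree for which $\chi(E\otimes\eta)\le0$. Then $h^0(E\otimes\eta)\le r(r+1)/2$.
\end{lem}

\begin{proof}
For general $\eta$ of degree $e$, let $E_\eta\subset E$ be the subbundle generically generated by ${\rm H}^0(E\otimes\eta)$, and let $r_e$ be its rank. The generic value of $h^0$ increases by $r_e$ from degree $e-1$ to degree $e$. So it suffices to exclude $0<r_{e-1}=r_e$ when $\chi\le0$.

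In that case $E_{\eta(-x)}=E_\eta$ for general $(\eta,x)$. Hence $E_\eta$ is a subbundle $E_1$ independent of $\eta$. As $\eta$ is general, the product ${\rm H}^1(\sO_C)\otimes{\rm H}^0(E_1\otimes\eta)\to{\rm H}^1(E_1\otimes\eta)$ vanishes. By Serre duality, every map $E_1\otimes\eta\to K_C$ kills all sections, and so is zero. Thus $\chi(E_1\otimes\eta)>0$, contrary to semistability.
\end{proof}

Until the end of Section 4 we take $|I|=N:=2r^2+1$. We fix a generic rational class $\xi_0$ of level one, depending only on $r$, whose weights are close to a small positive multiple of those of $\rho$. Let $Y$ be the moduli space of $\xi_0$-stable parabolic bundles and let $n=\dim Y$. It is smooth and projective, $L_{\xi_0}$ is ample on it, and neutral bundles descend to it. There is a morphism $Y\to X$ whose general fiber is a product of $N$ flag varieties. The unstable locus in $\sY$ has codimension at least $g-1$.

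\begin{prop}\label{lift}
Let $v$ be a divisorial valuation on $X$. One can choose $I$ and a divisorial valuation $\tilde v$ on $Y$ extending $v$ so that the following hold.
\begin{itemize}
\item[(1)] $A_Y(\tilde v)\le A_X(v)$.
\item[(2)] There are a point $E$ of the center of $\tilde v$, indices $i_x\in\{0,\pm1\}$ and a line bundle $\eta$ such that ${\rm H}^*(E'\otimes\eta)=0$, where $E'$ is obtained from $E$ by taking the lattice $E^{i_x}$ at each $x$.
\end{itemize}
\end{prop}

\begin{proof}
Write $X=R/\!/G$, where $R$ is a smooth parameter space of semistable bundles and $G$ is a projective linear group. Let $v=\ord_D$, with $D$ a divisor on a resolution $\tilde X$. The main component of $R\times_X\tilde X$ is closed and invariant, so it surjects onto $\tilde X$. An equivariant resolution of it therefore contains an invariant prime divisor $D'$ dominating $D$, with some ramification index $e$.

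Contraction with $\bigwedge^{\dim G}\mathfrak g$ identifies $\omega_R$ with the pullback of $\omega_X$. A local generator of $\omega_R$ has logarithmic order $A_R(D')$ along $D'$. The pullback of a generator of $\omega_X$ has logarithmic order $eA_X(D)$. The vector fields in $\mathfrak g$ are tangent to $D'$, so contraction does not lower this order. Hence $A_R(D')\le eA_X(D)$.

Pull $\ord_{D'}/e$ back to the bundle of flags over $R$. Its center consists of all flags on the bundles $E$ in the center of $D'$. Fix such an $E$. Its subbundles of the same slope form a family of dimension at most $r^2/4$. For general flags, each of them is therefore transversal to the flag at all but $r^2/4$ points of $I$, and $E$ is $\xi_0$-stable. The valuation thus descends to $Y$ and satisfies (1).

Take $\eta$ general with $-r<\chi(E\otimes\eta)\le0$. By Lemma \ref{gen}, $h^0+h^1\le N$. A general lower modification at a general point decreases a nonzero $h^0$ by one and preserves $h^1$. Dually, a general upper modification decreases a nonzero $h^1$. So (2) holds for general $I$ and general flags.
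\end{proof}

To reduce modulo $p$, we spread out all data over a finitely generated ring. We choose a sequence of geometric closed points, with residue fields $k$ of characteristic $p\to\infty$, that eventually leaves every proper closed subset. We take for $M$ a multiple of $r$ nearest to $p^{3/2}$. For each $m_0$, Theorem \ref{dec}(2) then applies when $p\gg0$.

\begin{lem}\label{vol}
Let $\tilde Y\to Y$ be a birational morphism, with $\tilde Y$ smooth and projective. Let $D_p$ be divisors in a fixed finitely generated group of divisors on $\tilde Y$, with $D_p/p\to D$. Then
$$\frac{h^0(\tilde Y_K,\sE_z(D_p))}{r^Mp^n}\longrightarrow\frac{\vol(D)}{n!},$$
where the volume is computed over $\mathbb C$. The same holds for $\sE_z^\vee$.
\end{lem}

\begin{proof}
We first prove the upper bound for line bundles. Adding a small ample class, we reduce to multiples of one big divisor $D$. Let $H_0$ be very ample and put $H=K_{\tilde Y}+(n+1)H_0$. For $e\gg0$ the sheaf $(F^e_*\omega)((n+1)H_0)$ is $0$-regular. By duality $F^e_*\sO$ embeds in $\sO(H)^{\oplus p^{en}}$. So the volume in characteristic $p$ satisfies
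$$\vol_p(D)/n!\le h^0(\tilde Y_k,jD+H)/j^n$$
for every $j$. This gives $\limsup\vol_p(D)\le\vol(D)$. The Okounkov bodies \cite{LM} for a fixed flag lie in a cube independent of $p$. Counting their lattice points gives $h^0(\tilde Y_k,jD)\le j^n(\vol_p(D)/n!+O(1/j))$, uniformly in $p$.

Now specialize all $z_j$ to a point $x\in I$. The bundle $E_x^{\otimes M}$ is filtered by line bundles $L_\mu$ of level zero, where $\mu$ is a sum of $M$ independent weights of the standard representation. The proportion with $|\mu|>\epsilon p$ is $O(\exp(-c\epsilon^2\sqrt p))$, and the cohomology of these terms is bounded by a power of $p$. They are negligible, and semicontinuity gives the upper bound.

If $D$ is ample, the same argument shows that the higher cohomology is negligible. The Euler characteristic then gives the lower bound. The lower bound for big $D$ follows by Fujita approximation over $\mathbb C$.
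\end{proof}

\section{The reduction arguments and the trace pairing}

Fix a $\Gamma$-invariant divisorial valuation $v$ on $X$. Put $A=A_X(v)$ and take $I$ and $\tilde v$ from Proposition \ref{lift}. The order of a section of a vector bundle is the least order of its components in a local frame. For a section $s$ on $Y$ we put
$$w(s)=\min_{\gamma\in\Gamma}\,(\gamma\tilde v)(s).$$
For a strictly dominant class $\xi$, let $G_\xi(t)$ be the limit, for divisible $j\to\infty$, of the proportion of ${\rm H}^0(L_{j\xi})$ on which $w\ge jt$. It is a ratio of volumes on a model that extracts all the $\gamma\tilde v$. Put
$$S(\xi)=\int_0^\infty G_\xi(t)\,dt.$$
This function is homogeneous of degree one. Let $\bar w(\lambda;m)$ be the mean of the jumping numbers of $w$ on $V(\lambda;m)$.

In characteristic $p\gg0$, the local formula for the trace at the generic point of the divisor of $\tilde v$ gives
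\begin{equation}\label{trace}
\tilde v(s)\le p\,\tilde v(\Tr s)+(p-1)A
\end{equation}
for local sections $s$ of $\omega_Y^{1-p}$. The same holds for each $\gamma\tilde v$.

We first find the distribution of the types in Theorem \ref{dec}. Let $\chi_a$ be the character of $\bigwedge^a$. The functions $u_a=\log(\chi_a(e^x)/\binom ra)$ are holomorphic coordinates at the origin of the quotient of the Cartan subalgebra by the Weyl group. Define a germ $\psi$ by
$$e^{\psi(u)}=\prod_{\alpha>0}\frac{\sinh(\alpha(x)/2)}{\alpha(x)/2},$$
and put $h=2g-2+N$.

\begin{prop}\label{nu}
Along a subsequence of primes, the proportion of $\rk\sF$ carried by the summands of type $m$ tends to $\nu(m)$, where $\nu$ is a probability measure on $\mathbb N^{r-1}$. We have $\nu(0)>0$. The moments of $\nu$ of order at most $(g-2)/2r$ are the derivatives of $e^{h\psi(u)}$ at $u=0$.
\end{prop}

\begin{proof}
We have $\rk\sF=r^Mp^n$. By Grothendieck--Riemann--Roch, and since $M/p^2\to0$, the class ${\rm ch}(\sF)/\rk\sF$ tends to $e^{c_1(Y)/2}/{\rm td}(Y)$. In positive degrees, ${\rm ch}(T_Y\oplus T_Y^\vee)=h\,{\rm ch}({\rm End}\,E_x)$. So the limit is $e^{h\psi}$, evaluated at the Chern roots of $E_x$.

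On the other hand, ${\rm ch}(\sF)$ is the character of the representation in Theorem \ref{dec}(1), restricted to the constant torus and evaluated at the same roots. The Chern classes of $E_x$ satisfy no relation in degree at most $g-2$ \cite{AB}. Hence the moments of order at most $g-2$ of a random weight of this representation converge to those prescribed by $e^{h\psi}$.

On a summand of type $m$, the second moment is at least $|m|/2$. The summands with $|m|>m_0$ therefore have proportion $O(1/m_0)$. By Cauchy--Schwarz they contribute $O(m_0^{-1/2})$ to the moments of order at most $(g-2)/2$. The other summands have normalized character $e^{\langle u,m\rangle}$, by Theorem \ref{dec}(2). Letting $m_0\to\infty$ gives the assertions on mass and moments.

A section of $\sF$ is an invariant vector of the representation (see \S\ref{ev}), so it lies in $\sF_0$. Lemma \ref{vol} gives $\nu(0)\ge\vol(L_\rho)/n!>0$.
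\end{proof}

Since $\sF$ is neutral, $\sum am_a\equiv0\bmod r$ on the support of $\nu$. For $\lambda$ dominant and neutral, let $\nu_\lambda$ be the probability measure proportional to
$$\nu(m)\dim V(\lambda;m)\prod_a\binom ra^{-m_a}.$$

\begin{prop}\label{transfer}
For $\lambda$ dominant and neutral of level $\ell\ge1$, we have
$$0\le S(\lambda+\rho)-\sum_m\nu_\lambda(m)\,\bar w(\lambda;m)\le A.$$
Moreover, $w(s)\le\ell A$ for every nonzero $s\in V(\lambda;m)$.
\end{prop}

\begin{proof}
We have ${\rm H}^0(\sF\otimes L_\lambda)={\rm H}^0(L_{p\lambda+(p-1)\rho}\otimes\sE_z)$. A section $s$ has an order $w'(s)$ on the left side and an order $w(s)$ on the right side. Its components in a local frame of $\sF$ are of the form $\Tr(sf)$. So \eqref{trace} gives
\begin{equation}\label{two}
0\le w(s)/p-w'(s)\le A.
\end{equation}
By Lemma \ref{vol}, the distribution of $w/p$ tends to the one given by $G_{\lambda+\rho}$.

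The filtration by $w'$ respects the decomposition $\bigoplus\sF_\ba$. Each $\sF_\ba$ becomes trivial on a fixed product of affine Schubert varieties dominating $\sY$. Hence $h^0(\sF_\ba\otimes L_\lambda)\le c_\lambda\rk\sF_\ba$, with $c_\lambda$ independent of $p$. Thus the summands with $|m|>m_0$ carry a proportion $O(1/m_0)$ of the sections.

For the other summands, $y$ is generic over $k$. By generic base change on $C^{|m|}$,
\begin{equation}\label{bc}
h^0(\mathcal K\otimes\sF_\ba)={\rm length}(P)\cdot h^0(\mathcal K\otimes\sE_\ba)
\end{equation}
for every coherent sheaf $\mathcal K$ on $Y_k$. Apply this to the valuation ideals of $w$, twisted by $L_\lambda$. For $p\gg0$, the distribution of $w'$ on such a summand is then that of $w$ on $V(\lambda;m)$. So the distribution of $w'$ tends to the $\nu_\lambda$-mixture of these distributions, and \eqref{two} gives the first assertion.

Nonzero sections of $\sF$ vanish nowhere. So \eqref{two} with $\lambda=0$ gives $G_\rho(t)=0$ for $t>A$. As $L_\rho$ is big, $w\le jA$ on the nonzero sections of $L_{j\rho}$. If $\mu$ is dominant of level $\ell$, then $\ell\rho-\mu$ is dominant, and a multiple of it is effective. This proves the second assertion when $m=0$. The general case follows by specializing all $y_i$ to a point of $I$, where $\sE_\ba$ is filtered by line bundles.
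\end{proof}

Let $E'$ and $\eta$ be as in Proposition \ref{lift}(2). The line bundle $L_\Lambda=\det R\Gamma(E'\otimes\eta)^{-1}$ is neutral and dominant of level one. Its theta group is a Heisenberg extension of $\Gamma$. This group has a unique irreducible representation $\mathbb H$ with the standard central character, and $\dim\mathbb H=r^g$ (see \cite{BNR}). The neutral bundles $\sE_\ba$ and $\sE_z$ admit $\Gamma$-linearizations (see \S\ref{hecke}). By Lemma \ref{ver}, each $V(\Lambda;m)$ with $r\mid\sum am_a$ is isomorphic to $\mathbb H$.

\begin{lem}\label{nonzero}
Let $\sum a_i=rj$ and let the $y_i$ be general. The contraction
$${\rm H}^0(L_\Lambda\otimes\sE_\ba)\otimes{\rm H}^0(L_\Lambda\otimes\sE_\ba^\vee)\longrightarrow L_{2\Lambda}|_E$$
at the point $E$ of Proposition \ref{lift}(2) is nonzero.
\end{lem}

\begin{proof}
Choose $y_0\notin I$, a coordinate $t$ at $y_0$ and a local frame $(e_c)$ of $E'\otimes\eta$. The space $Q={\rm H}^0(E'\otimes\eta(jy_0))$ has a basis with principal parts $t^{-b}e_c$, for $1\le b\le j$. Evaluation at the $y_i$ gives a map $\det Q\to\bigotimes\bigwedge^{a_i}E_{y_i}$. This is the value at $E$ of a global section of $L_\Lambda\otimes\sE_\ba$. The Serre dual bundle, with the dual frame, gives a section of $L_\Lambda\otimes\sE_\ba^\vee$ in the same way.

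Put $t(y_i)=\epsilon t_i$, with distinct nonzero real numbers $t_i$. As $\epsilon\to0$, the two tensors, suitably rescaled, tend to the same real tensor. Its entries are maximal minors of the matrix $(t_i^{-b}e_c)$. Choose sets of $a_i$ indices $c$ consecutively modulo $r$, so that each $c$ is used $j$ times. The corresponding minor is a product of Vandermonde determinants, and is nonzero. The limit of the contraction is therefore a nonzero sum of squares.
\end{proof}

\begin{prop}\label{margin}
$S(\rho+\Lambda)\le A/2$.
\end{prop}

\begin{proof}
The trace identifies $\sF^\vee$ with $F_*(\omega^{(1-p)/2}\otimes\sE_z^\vee)$. Put
$$U=\bigoplus_{|m|\le m_0}{\rm H}^0(\sF_\ba\otimes L_\Lambda),\qquad U'=\bigoplus_{|m|\le m_0}{\rm H}^0(\sF_\ba^\vee\otimes L_\Lambda).$$
As in the proof of Proposition \ref{transfer}, these omit a proportion $O(1/m_0)$ of the sections.

The group $\Gamma$ preserves each $\sF_\ba$ and its radical filtration. Since $p\nmid r$, we can refine the latter to a $\Gamma$-stable filtration whose quotients are $\sE_\ba$, twisted by characters of $\Gamma$. By \eqref{bc} and its dual version, $U$ and $U'$ are then filtered by copies of $\mathbb H$. Write $U=\mathbb H\otimes U_0$ and $U'=\mathbb H\otimes U_0'$.

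For $\vartheta,\vartheta'\in\mathbb H$, consider the pairing $(s,s')\mapsto\Tr(ss')(E)$ between $\vartheta\otimes U_0$ and $\vartheta'\otimes U_0'$. Its matrix is triangular for these filtrations. The diagonal entries are values of the forms in Lemma \ref{nonzero} at generic points $y$. For $p\gg0$ and general $\vartheta,\vartheta'$, the pairing is therefore perfect.

The point $E$ lies in the center of $\tilde v$. By \eqref{trace}, the pairing vanishes whenever $w(s)+w(s')>(p-1)A$. Since $w$ is $\Gamma$-invariant, it has the same distribution on $\vartheta\otimes U_0$ as on $U$, and likewise for $U'$. Let $p\to\infty$ and then $m_0\to\infty$. Lemma \ref{vol} gives
$$G_{\rho+\Lambda}(t)+G_{\rho+\Lambda}(A-t)\le1$$
for all real $t$. So $G_{\rho+\Lambda}$ vanishes beyond $A$, and integration over $[0,A]$ finishes the proof.
\end{proof}

The next result is proved in Section 4.

\begin{thm}\label{comp}
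Fix a strictly dominant class $\xi$ of level one. Then $S(\xi)\ge S(v)-o(1)A$ as $g\to\infty$, uniformly in $C$, $L$ and $v$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{ineq}]
The class $\xi=(\rho+\Lambda)/(r+1)$ is strictly dominant of level one, and lies in a finite set depending only on $r$. Theorem \ref{comp} and Proposition \ref{margin} give $S(v)\le A/(2r+2)+o(1)A$.
\end{proof}

\section{Variation of parabolic weights}

This section proves Theorem \ref{comp}. Consider any sequence of data $(C,L,v)$ with $g\to\infty$. We may pass to subsequences, and we rescale the valuations so that $A=1$. Then $0\le S(\xi)\le1$ in level one, by Proposition \ref{transfer}.

The strictly dominant classes of level one form a product $\mathfrak A$ of $N$ open alcoves. We take the vertex $\sL$ as origin and write $\mathfrak C$ for the open cone over $\mathfrak A$ at this vertex. Thus $\delta\xi$ denotes the class $(1-\delta)\sL+\delta L_\xi$. Put $\Delta(\xi)=\prod_{x,\,\alpha>0}\sin\pi\langle\xi_x,\alpha\rangle$ and
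$$\delta_i=g^{-(2i-1)/8}\qquad(1\le i\le5).$$

\begin{lem}\label{lim}
Along a subsequence, $S$ converges locally uniformly on $\mathfrak A$ to a continuous function $S_0$. Each $\xi\mapsto S(\delta_i\xi)$ converges locally uniformly on $\mathfrak C$ to a continuous function $S_i$. Moreover $S_5(\xi_0)\ge\limsup S(v)$.
\end{lem}

\begin{proof}
The volume is log-concave \cite{LM}. By Pr\'ekopa's theorem, so is
$$(1+S(\xi))\vol(L_\xi)=\int_{-1}^\infty\vol(L_\xi)\,G_\xi(t)\,dt.$$
By \eqref{verl}, $\vol(L_\xi)=c_g\Delta(\xi)(1+o(1))$ uniformly on $\mathfrak A$. At each of the scales considered, a normalization of this log-concave function is therefore locally bounded above and away from zero. This gives the convergence.

Put $\delta=\delta_5$ and $n'=\dim X$. Let $b$ be the degree of $L_{\xi_0}$ on a general fiber of $Y\to X$. Apply Fujita approximation to $\sL-tD$, where $v=\ord_D$, and keep one term in the binomial expansion of a sum of nef classes. We get
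$$\vol(L_{\delta\xi_0})\,G_{\delta\xi_0}((1-\delta)t)\ge\binom n{n'}(1-\delta)^{n'}\delta^{n-n'}b\,\vol(\sL-tD).$$
By \eqref{verl}, $\vol(L_{\delta\xi_0})=(1+o(1))\binom n{n'}\delta^{n-n'}b\vol(\sL)$. Since $n'\delta\to0$, integration in $t$ gives the last assertion.
\end{proof}

From now on $r\mid\ell$, and the weights $\lambda_x$ lie in the root lattice. By \eqref{verl}, $\nu_\lambda$ differs by $o(1)$ in total variation from the probability measure
$$\nu_\ell(m)\ \propto\ \nu(m)\prod_a\Bigl(d_a\Big/\binom ra\Bigr)^{m_a},$$
which depends only on the level.

\begin{lem}\label{coupling}
There are a nonzero vector $\zeta\in\mathbb R_{\ge0}^{r-1}$ and a constant $c_0$, depending only on $r$, with the following property. Let $\epsilon>0$, and suppose that $\sqrt h/\ell^2$ has a finite limit. Then there are random vectors $m,m'$, each with law $\nu_\ell$, such that
$$m-m'=(\epsilon\zeta+o(1))\sqrt h\quad\text{and}\quad m-m'\ge0$$
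with probability at least $1-c_0\epsilon-o(1)$.
\end{lem}

\begin{proof}
Let $u\ge0$ with $|u|=O(h^{-1/2})$, and put $q=\lfloor(g-2)/2r\rfloor$. We use Taylor's formula for $e^{-x}$ on $x\ge0$, Proposition \ref{nu}, and Cauchy's estimate on the circle of radius $2$. They give
$$\sum_m\nu(m)e^{-\langle u,m\rangle}=e^{h\psi(-u)}+O\bigl(2^{-q}e^{O(\sqrt h)}\bigr)=(1+o(1))\,e^{h\psi(-u)}.$$
The measure $\nu_\ell$ is the tilt of $\nu$ by such a vector, of size $O(\ell^{-2})$. So under $\nu_\ell$, the Laplace transform of $(m-h\nabla\psi(0))/\sqrt h$ converges on the closed positive orthant. The limit is the transform of a Gaussian with covariance $Q={\rm Hess}\,\psi(0)$. Hence these vectors converge in law to that Gaussian.

Let $J$ be the set of $a$ with $\partial_a\psi(0)>0$. The mean of $m_a$ under $\nu$ is $h\,\partial_a\psi(0)$, so $m_a=0$ almost surely for $a\notin J$. The set $J$ is nonempty, because $\psi$ has a nonzero quadratic term in $x$.

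Suppose that $c\in\mathbb R^J_{\ge0}$ lies in $\ker Q$. Then $\langle c,m\rangle$ is $\nu$-almost surely constant. The constant is zero, since $\nu(0)>0$, and so $c=0$. By Stiemke's lemma, the image of $Q$ contains a vector $\zeta\in\mathbb R^J_{>0}$. Translation by $\epsilon\zeta$ changes the limiting Gaussian by at most $c_0\epsilon$ in total variation. A maximal coupling of the two Gaussians and Skorokhod's representation give $m$ and $m'$.
\end{proof}

Define a step of type $a$ on the weights of level $\ell$ at one point as follows. It passes from $t$ to a dominant weight $t+\varepsilon$ of level $\ell$, where $\varepsilon$ is a weight of $\bigwedge^a$, with probability $d(t+\varepsilon)/(d_ad(t))$.

Let $j\in\mathbb N^{r-1}$ satisfy $r\mid\sum aj_a$. Divide $j$ into $N$ parts of size $j/N+O(1)$, each satisfying the same congruence. Perform the corresponding steps independently at the $N$ points, and let $P_j(\lambda,\mu)$ be the transition probability.

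\begin{lem}\label{walk}
Let $j=(\epsilon\zeta+o(1))\sqrt h$.
\begin{itemize}
\item[(1)] Let the weights $\lambda_x$ be fixed and let $\ell\ge g^{1/3}$. Then $P_j(\lambda,\cdot)$ is within $o(1)$, in total variation, of a probability measure independent of $j$. Under this measure $\mu/g^{1/4}$ is tight in $\mathfrak C$.
\item[(2)] Let $\epsilon\sqrt h/\ell^2\to\tau$. Then, uniformly in $\lambda$, $P_j(\lambda,\cdot)$ is within $f(\tau)+o(1)$ of the probability measure proportional to $d(\mu)^2$, where $f(\tau)\to0$ as $\tau\to\infty$.
\end{itemize}
\end{lem}

\begin{proof}
It suffices to treat one point.

(1) With probability tending to one, the walk stays within distance $g^{0.3}$ of the origin. On such paths $d$ may be replaced by the ordinary dimension, because $|j|/\ell^2\to0$. So up to $o(1)$, $P_j(\lambda,\mu)$ is the proportion of the $\mu$-isotypic part in $V_\lambda\otimes\bigotimes_a(\bigwedge^a)^{\otimes j_a}$. Laplace's method in Weyl's integration formula (cf.\ \cite{Bi}) shows that this is asymptotic to
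$$c\,\sigma^{1-r^2}\prod_{\alpha>0}\langle\mu,\alpha\rangle^2\,e^{-|\mu|^2/2\sigma^2},$$
uniformly for $\mu/\sigma$ in compact subsets of the open chamber. Here $\sigma^2$ is the variance of a weight of the tensor product, which is linear in $j$. The limiting density has mass one, so the convergence holds in total variation.

(2) Let $(\mathsf S_{\lambda t})$ be the matrix that diagonalizes the fusion rules \cite{Be}, and let $\chi_a(t)$ be the eigenvalue of fusion with $\bigwedge^a$ indexed by $t$. Then
$$P_j(\lambda,\mu)=\mathsf S_{\mu0}^2\sum_t\frac{\mathsf S_{\lambda t}\,\overline{\mathsf S_{\mu t}}}{\mathsf S_{\lambda0}\,\mathsf S_{\mu0}}\prod_a\Bigl(\frac{\chi_a(t)}{d_a}\Bigr)^{j_a}.$$
Each of the $r$ vertices $t$ contributes $1$ to the sum. Let $\|t\|$ be the distance from $t$ to the nearest vertex. The first factor is at most $d(t)^2$ in absolute value, so it is bounded by a polynomial in $\|t\|$. The function $|\chi_a|$ attains its maximum only at the center of ${\rm SU}(r)$, and does so nondegenerately. Hence $|\chi_a(t)|/d_a\le\exp(-c\|t\|^2/\ell^2)$. Summing over $t$ proves (2).
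\end{proof}

\begin{proof}[Proof of Theorem \ref{comp}]
Specialize a point $y_i$ of type $a$ to $x\in I$, and filter $\bigwedge^aE_x$ by line bundles. By semicontinuity, the dimension of $\{w\ge t\}$ in $V(\lambda;m)$ is at most the sum of the corresponding dimensions in the $V(\lambda+\varepsilon;m-e_a)$. Iterating, and using \eqref{verl} and \eqref{pieri}, we obtain
\begin{equation}\label{collide}
\bar w(\lambda;m)\le(1+o(1))\sum_\mu P_{m-m'}(\lambda,\mu)\,\bar w(\mu;m')\qquad(m\ge m').
\end{equation}

Write $\hat\lambda=(\lambda+\rho)/(\ell+r)\in\mathfrak A$. Let $\Pi$ be the measure in either part of Lemma \ref{walk}, and put $f=0$ in part (1). Average \eqref{collide} over the coupling of Lemma \ref{coupling}. Since $\bar w\le\ell$, Proposition \ref{transfer} applied to both sides gives
\begin{equation}\label{sub}
S(\hat\lambda)\le\sum_\mu\Pi(\mu)S(\hat\mu)+O(\epsilon+f)+o(1).
\end{equation}

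Let $1\le i\le4$. Fix the weights $\lambda_x$ and a number $b>0$, and take $\ell\sim b/\delta_{i+1}$. Then $\hat\lambda/\delta_{i+1}$ tends to $(\lambda_x+\rho_x)_x/b$, and such points are dense in $\mathfrak C$. By Lemma \ref{walk}(1), $\hat\mu/\delta_i$ is tight in $\mathfrak C$. Letting $g\to\infty$ and then $\epsilon\to0$ in \eqref{sub}, we find
$$\sup S_{i+1}\le\sup S_i.$$

Next take $\ell^2\sim\epsilon\sqrt h/\tau$. The points $\hat\lambda$ now form a grid of mesh $O(g^{-1/4})=o(\delta_1)$. So \eqref{sub} applies near any point $\xi\in\mathfrak A$, and also near any point $\delta_1\xi$ with $\xi\in\mathfrak C$. Use Lemma \ref{walk}(2), and let $g\to\infty$, then $\tau\to\infty$ and $\epsilon\to0$. This gives
$$\max(\sup S_1,\ \sup S_0)\le\int_{\mathfrak A}S_0\,\Delta^2\Big/\int_{\mathfrak A}\Delta^2.$$
Hence the continuous function $S_0$ is constant. With Lemma \ref{lim} we conclude that
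$$S_0\ge\sup S_1\ge\dots\ge\sup S_5\ge\limsup S(v).\qedhere$$
\end{proof}

\section{Frobenius direct images on the stack of parabolic bundles}

This section proves Theorem \ref{dec}. We work over $K$. After shifting a chain of lattices and twisting by a line bundle, we may assume that $L=\sO_C$.

\subsection{Proof of Theorem \ref{dec}(1)}\label{ev}
The sheaf $\sF$ is coherent, because on a smooth chart it is a subsheaf of the Frobenius direct image of the chart. The bundle $\omega^{(1-p)/2}\otimes\sE_z$ is a sum of copies of $\sO(p-1)$ on the fibers of each $\pi=\pi_{x,i}$, and $F_*\sO_{\mathbb P^1}(p-1)$ is trivial. Factor $F$ through the relative Frobenius of $\pi$. Flat base change then gives $\sF=\pi^*\pi_*\sF$. This is the familiar property of the Steinberg weight on a flag variety.

Put $O=\sO(C\setminus I)$. Then $\sY={\rm SL}_r(O)\backslash Fl$, where $Fl$ is a product of affine flag varieties. It is reduced, and is a union of normal Schubert varieties \cite{Fa}. Any two points are joined by a chain of fibers of the $\pi_{x,i}$, so $\sF$ is locally free. It is trivial on all Bott--Samelson varieties, hence on $Fl$. So $\sF$ is associated with an algebraic representation of ${\rm SL}_r(O)$ on the finite-dimensional space ${\rm H}^0(Fl,\sF)$.

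Let $J$ be the set of $f\in O$ for which the elementary matrix $e_{12}(f)$ acts trivially. It is nonzero for reasons of dimension. Since $r\ge3$, the commutator relations show that it is an ideal. By \cite[Theorem 4.1]{BMS}, the congruence subgroup of level $J$ acts through the central group $SK_1(O,J)$. That group consists of Mennicke symbols of pairs $(f,f')$, which are multiplicative in $f'\in(O/f)^\times$. Adding a multiple of $f'$ to $f$, we can make $O/f$ reduced. Hence $SK_1(O,J)$ is divisible.

The determinant of a simple subquotient defines a line bundle on $\sY$ of degree zero on all fibers, so it is trivial. Therefore $SK_1(O,J)$ acts with finite exponent, and being divisible it acts trivially. This proves (1), with $\sO_Z=O/J$.\qed

\subsection{Hecke operators}\label{hecke}
In the rest of this section we use the linear form of the trace. For a smooth morphism with relative coordinates $q_j$, put
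$$\tr(f\,dq^{1-p})=\prod_j(-\partial_{q_j}^{\,p-1})f.$$
This is independent of the coordinates and is transitive in towers. On proper connected fibers the result is constant. It can then be computed at any point, and on an affine space chart it is the coefficient of $\prod q_j^{p-1}$.

Fix $\ba=\sum a_yy$ with $\sF_\ba\ne0$, and let $W$ be the corresponding representation. Extend $W$ to ${\rm GL}_r(\sO_Z)$ by letting a scalar $f$ act as $\prod f(y)^{a_y}$. Let $\sB$ be the stack of parabolic bundles with no condition on the determinant. Put $\sA=\det R\Gamma(\sEnd E)^{-1}$, where endomorphisms preserve the flags. Then $\sA|_\sY=\omega_\sY^{-1}$. For a line bundle $\Xi=\sO(\sum n_ww)$ with $\Xi^r\cong\sO(z-p\ba)$, put
$$\sH=\sA^{(p-1)/2}\otimes\sE_z\otimes F^*\sF_\ba^\vee\otimes\bigotimes_w(\det E_w)^{-n_w}.$$
The points $w$ can be moved away from any given finite set.

By Weil reciprocity, $\sH$ is equivariant for tensoring $E$ with line bundles. Its sections are invariant under the Jacobian, which is proper. So the space $V^d$ of sections in degree $d$ depends only on $d$ modulo $r$. It is finite-dimensional, because each component of $\sB$ is dominated by a projective variety. Put $V=\bigoplus_{d\in\mathbb Z/r}V^d$.

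Restriction to $\sY$ identifies $V^0$ with a $\Gamma$-eigenspace in ${\rm H}^0(\sY,\sH)=\Hom(\sF_\ba,\sF)$. By the Weil pairing, every eigenspace arises from some choice of $\Xi$.

Let $u\notin I\cup z\cup Z$. The subsheaves $E(-u)\subset E'\subset E$ of colength $i$ form a Grassmannian $Gr$. The line $\sA(E')\otimes\sA(E)^{-1}$ is the relative determinant of the lattices $\sEnd E$ and $\sEnd E'$. Their quotients by their intersection are $T_{Gr}$ and $T_{Gr}^\vee\otimes K_{C,u}^{-1}$. Hence
\begin{equation}\label{half}
\sA(E')\otimes\sA(E)^{-1}=\omega_{Gr}^{-2}\otimes K_{C,u}^{\,i(r-i)}.
\end{equation}
For $\phi\in V$ we can thus define $(H_i(u)\phi)(E)=\tr_{Gr}\phi(E')$. Put $\Omega=K_C(I)$. Then $H_i$ is a rational section of ${\rm End}(V)\otimes\sN_i$, where
$$\sN_i=\Omega^{(p-1)i(r-i)/2}\otimes\Xi^i.$$
Modifications at distinct points commute, so all the $H_i(u)$ commute. The operator $H_r$ is a scalar, with divisor $z-p\ba$.

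We need a formula for products. Fix a coordinate $t$ and a frame of $E$ near a point outside $I\cup z\cup Z$. Let $P_1,\dots,P_r$ be monic polynomials with roots infinitesimally near that point. Put $h_a=P_a\cdots P_r$ and $h=\diag(h_a)$. The \emph{cell} of $h$ is the affine space of upper unitriangular matrices $n$ with $\deg n_{ab}<\deg(h_a/h_b)$. To $n$ we attach the lattice spanned by the columns of $nh$.

The cell is the product of the big cells of the successive Grassmannians, since both parametrize $U[t]/hU[t]h^{-1}$ for the unitriangular group $U$. The relative determinant is defined on the affine space of all pairs $(n,h)$. It is trivial there, and every unit is a constant. Therefore
\begin{equation}\label{cell}
\text{coefficient of $n^{p-1}$ in }\phi(nh)\ =\ c\prod_i\prod_{P_i(u)=0}H_i(u)\,\phi\,(E).
\end{equation}
Here $n^{p-1}$ is the product of the $(p-1)$th powers of all coordinates, and $c\in k^\times$ depends only on the degrees.

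\subsection{The eigenvalues}
Let $(\beta_1,\dots,\beta_r)$ be a joint eigenvalue of the $H_i$. Put $\beta_0=1$ and
$$\gamma_i=\beta_i/\beta_{i-1},\qquad\theta_i=\gamma_{i+1}/\gamma_i.$$
By (1) below, $\theta_i$ is a well-defined rational section of $\Omega^{1-p}$.

\begin{prop}\label{eig}
\begin{itemize}
\item[(1)] Each $\beta_i$ generates $\sN_i$ at the points of $I$, and $\tr\theta_i=c_i$ for constants $c_i\in k^\times$.
\item[(2)] In local trivializations, the operator
$$\sD=(\partial-\gamma_r'/\gamma_r)\cdots(\partial-\gamma_1'/\gamma_1)$$
has regular coefficients outside $I\cup z$.
\item[(3)] Let $y\notin I$. Suppose that a generalized eigenvector has a nonzero component in the weight space of $W^\vee$ of weight $\mu\in\mathbb Z^r$ at $y$. Then $\ord_y\beta_i\ge p(\mu_1+\dots+\mu_i)$.
\item[(4)] The divisors $\ba$ and $z$ are disjoint, and $\beta_1,\dots,\beta_{r-1}$ are units at each $z_j$.
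\end{itemize}
\end{prop}

\begin{proof}
(1) We first show that
\begin{equation}\label{cartier}
\tr\bigl(H_{i-1}H_i^{p-2}H_{i+1}\bigr)=c_iH_i^p\qquad(0<i<r),
\end{equation}
where $H_0=1$ and the trace is taken on $C$. Work at a general point $t=0$. Let $\kappa=(p,\dots,p,p-1,1,0,\dots,0)$, with $p-1$ in place $i$. For $n$ in the cell of $t^\kappa$, consider the matrix
$$n\cdot\diag\Bigl(e,\dots,e,\begin{pmatrix}(t-w)^{p-1}&b\\b'&t-w\end{pmatrix},1,\dots,1\Bigr),\qquad e=t^p-w^p-bb'.$$
The relative determinant is trivial on the affine space with coordinates $(n,w,b,b')$. On $b=b'=0$ we recover the cells of $(t-w)^\kappa$.

Let $T$ be the normal hypersurface $bb'=-w^p$. At its smooth points, where $(b,b')\ne0$, the lattice has elementary divisors $t^p$ ($i$ times) and $1$. The matrix has the form $t^\kappa(1+O(t^{-1}))$, so it is determined by its lattice. Both $T$ and the orbit of such lattices have dimension $pi(r-i)$. Thus the smooth locus of $T$ is open in this orbit, which in turn is open in the $p$-fold iterated Grassmannian that computes $H_i(0)^p$.

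All units on the smooth locus of $T$ are constant. So \eqref{half} turns $\phi$ into $f\cdot(dn\,dw\,db/b)^{1-p}$, up to a constant, where $f$ is the function on $T$ representing $\phi$. Write
$$f=f_0(n,w)+\sum_{j>0}\bigl(f_j(n,w)\,b^j+f_{-j}(n,w)\,b'^j\bigr).$$
The trace is constant, so it equals the coefficient of $n^{p-1}w^{p-1}$ in $f_0$. Modulo $w^p$, $f_0$ is the restriction of $f$ to $b=b'=0$. Now \eqref{cell} for $h=(t-w)^\kappa$ gives \eqref{cartier}.

Next let $x\in I$, and let $\varpi$ be the matrix that shifts the chain at $x$ by one step, so that $\varpi^r=t$. The matrices $\varpi+\diag(q_1,\dots,q_r)$ define parabolic subsheaves of colength one at $u=\pm q_1\cdots q_r$. For fixed $u\ne0$ they form an open torus in $\mathbb P^{r-1}$.

The diagonal torus and loop rotation together act on this $\mathbb A^r$ with a dense orbit. A generator of the relative determinant is invariant, because $\sEnd E'=\sEnd E$ at the origin. So \eqref{half} sends it to a constant multiple of the invariant element $(dq/du)^{-2}(du/u)^{r-1}$. Hence $H_1(u)\phi$ is the constant term, on the torus, of a function regular in $q$. Its limit at $u=0$ is the value of $\phi$ at the shifted chain. Thus $H_1$ is regular and invertible at $x$, and $\ord_x\beta_1=0$.

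By \eqref{cartier}, all $\beta_i$ are now nonzero and $\tr\theta_i=c_i$. The last equation forces $\ord_x\theta_i\le0$ in $\Omega^{1-p}$. So $i\mapsto\ord_x\beta_i$ is concave. It vanishes at $0$, $1$ and $r$, hence identically. We also obtain $\theta_i(x)=c_i$.

(2) Center $t$ at $u$, and put $\mathfrak g_-=t^{-1}\mathfrak{gl}_r[t^{-1}]$. Regluing a framed bundle lets $U(\mathfrak g_-)$ differentiate $\phi$. Here we use the trivialization of the relative determinant that is invariant under loop rotation. These derivatives transform as the vacuum module whose level is $(p-1)/2$ times the Killing form, which is the critical level.

Let $[\partial,E_{ab}t^{-j}]=jE_{ab}t^{-j-1}$. By \cite[Theorem 3.1]{CM}, the coefficients of the column determinant of $(\delta_{ab}\partial+E_{ab}t^{-1})$ are invariant under ${\rm GL}_r[[t]]$. They are defined over $\mathbb Z$, so the invariance persists in characteristic $p$. As in \cite{BD}, each coefficient $\Sigma$ gives an endomorphism $\Sigma(u)$ of $V$. It is regular for all $u\notin I\cup z$. This includes $u\in Z$, since $F^*\sF_\ba^\vee$ carries its canonical connection.

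We order the columns from $r$ down to $1$. Then $\Sigma$ is congruent to the corresponding coefficient $\bar\Sigma$ of $(\partial+E_{rr}t^{-1})\cdots(\partial+E_{11}t^{-1})$, modulo terms that begin with some $E_{ab}t^{-j}$ with $a<b$ and $j\le r$.

Apply \eqref{cell} to $\Sigma\phi$, with $u$ generic and all $P_i=t^r$. Right multiplication by $1+\epsilon E_{ab}t^{-j}$, for $a\le b$, preserves the family of cells. It respects the trivializations, because their ratio is a unit invariant under the contracting action of loop rotation. For $a<b$ it gives a divergence-free vector field on the cell, which contributes nothing to the coefficient of $n^{p-1}$. For $a=b$ it replaces $h_a$ by $h_a(1+\epsilon t^{-j})$. This multiplies the right side of \eqref{cell} by
$$1-\epsilon\,{\rm res}\bigl(t^{-j}\,d\log(H_a/H_{a-1})\bigr).$$
The $H_i(u)$ are generically invertible by (1). So $\Sigma(u)$ equals $\bar\Sigma$ with $E_{aa}t^{-1}$ replaced by $-\partial\log(H_a/H_{a-1})$. The coefficients of $\sD$ are thus eigenvalues of regular endomorphisms, and they are regular.

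(3) Take $j=p^e$ large. Then $H_i(u)^j\phi=\beta_i(u)^j\phi$. Also $(t-u)^j=(-u)^j$ on the part of $Z$ at $y=\{t=0\}$. Compute the trace for $H_i(u)^j$ at the lattice $\diag((t-u)^j,\dots,(t-u)^j,1,\dots,1)$, which has $i$ nontrivial entries.

In the frame of $E'$, the section $\phi(E')$ is regular at $u=0$. The map $\sE_z(E')\to\sE_z(E)$ is regular as well. The change of frame on $F^*W^\vee$ is a matrix of $p$th powers, so it commutes with the trace. On the weight $\mu$ it has order $pj(\mu_1+\dots+\mu_i)$. Taking $E$ general gives (3).

(4) Let $f_z$ be the canonical section of $\sO(z)$. For $0<i<r$ put $\Psi=\beta_i^r(f_z/\beta_r)^i$. Compute the trace for $H_i(u)^r$ at a point where $E'=E(-iu)$. This shows that $H_i^rH_r^{-i}$ is locally a differential operator on $\omega^{(1-p)/2}\otimes\sE_z$, extended to $\sH$ by the canonical connection. That operator is defined for all $z$ and all $u\notin I\cup z$. It acts on the sections over the Frobenius neighborhood of a point, and $\beta_i^r\beta_r^{-i}$ is among its eigenvalues there. Moreover $\Psi$ is regular on $C$, by (1) and by (3) with $\mu$ dominant.

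Choose a valuation of $K$ under which $z_1$ specializes to $x\in I$ and the other $z_j$ stay generic. By the preceding remarks, $\Psi$ is integral for this valuation. Since $\theta_a(x)=c_a$ for all $a$, we have $|\Psi(x)|=|t(z_1)|^i$, where $t$ is a coordinate at $x$. Hence $\ord_{z_1}\Psi\le i$.

Let $a$ be the multiplicity of $z_1$ in $\ba$, and let $\mu$ be a dominant weight as in (3) at $z_1$. Its sum is $-a$, and
$$i\ \ge\ r\ord_{z_1}\beta_i+ipa\ \ge\ p\bigl(r(\mu_1+\dots+\mu_i)+ia\bigr)\ \ge\ 0.$$
The last bracket is positive unless $\mu$ is constant. So $\mu=0$, $a=0$ and $\ord_{z_1}\beta_i=0$.
\end{proof}

\subsection{Proof of Theorem \ref{dec}(2)}
We attach a connection to an eigenvalue and count parameters. On the generic fiber of $\bigoplus_{a=1}^r\Omega^{-p(a-1)}$, let $\nabla$ be the canonical connection plus $\sum\theta_a$. In local frames, $\nabla_\partial e_a=\theta_ae_{a+1}$. Put $\sN=\sN_1$ and $s=\beta_1e_1$. Then $\sD s=0$.

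Let $\sigma$ be the sheaf locally generated by $s$ and its derivatives along $\Omega^{-1}$, so that $s\in{\rm H}^0(\sN\otimes\sigma)$. Outside $I\cup z$ it has the basis $s,s',\dots,s^{(r-1)}$, by Proposition \ref{eig}(2). At $I\cup z$ it has the basis $e_1,\dots,e_r$, by (1) and (4).

Let $\sigma_a$ be the image of $\sigma$ modulo $e_{a+1},\dots,e_r$. The kernel $\sP_a$ of $\sigma_a\to\sigma_{a-1}$ is stable under $\nabla$. Hence $\sP_a=\Omega^{-p(a-1)}(pG_a)$, for a divisor $G_a$ supported outside $I\cup z$. Since $\tr\theta_a=c_a$, the $p$-curvature sends $e_a$ to $-c_ae_{a+1}$ modulo later terms. It preserves $\sigma$, so
$$D_a:=G_{a+1}-G_a\ge0.$$
The Wronskian of $s$ in $\sigma_a$ has the effective divisor
\begin{equation}\label{wr}
B_a=\dv\beta_a+p(G_1+\dots+G_a).
\end{equation}
Its multiplicities are less than $p$: outside $I\cup z$ they are at most $a(r-a)$, because $r-1$ derivatives of $s$ suffice to generate $\sigma_a$. We have $B_r=z$, and therefore $\sum G_a=\ba$. In particular, every simple point of $\sum D_a$ belongs to $\ba$, and every point of $\ba$ belongs to $\sum D_a$. With $q_a=\deg(\sN\otimes\sP_a)$, we have
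\begin{equation}\label{deg}
\begin{gathered}
\deg B_a-\deg B_{a-1}=q_a+(a-1)\deg\Omega,\\
q_{a+1}=q_a+p(\deg D_a-\deg\Omega).
\end{gathered}
\end{equation}

Twist $\sigma$ by $\sO(-pG_1)$ and $\sN$ by $\sO(pG_1)$. Let $K_a$ be the algebraic closure of the field generated over $k$ by the points of $B_1,\dots,B_a$ and $D_1,\dots,D_{a-1}$. The data $(\sN,\sigma_a,\nabla,s)$ are defined over $K_a$. Conversely they determine these divisors, since the flag consists of the kernels of the powers of the $p$-curvature. Let $\tau_a$ be the transcendence degree of $K_a$ over $k$, and let $t_a$ be that of the points of $D_a$ over $K_a$. Clearly $\tau_1\le\deg B_1$ and $\tau_r\ge M$.

\begin{lem}\label{count}
We have $\tau_a\le\deg B_a+g$. If $q_{a+1}>2g-2$, then
$$\tau_{a+1}-\tau_a\le\deg B_{a+1}-\deg B_a-(\deg D_a-t_a).$$
\end{lem}

\begin{proof}
Let $K'$ be the algebraic closure of the field of definition of $\sN$ and $B_a$. Choose a rational coordinate and a rational trivialization of $\sN$ over $K'$. The coefficients of the monic equation of order $a$ satisfied by $s$ in $\sigma_a$ have poles only at $K'$-points. They are differential polynomials in logarithmic derivatives. So they are integral for the Gauss extension to $K(C)$ of every valuation of $K$ over $K'$, and hence are defined over $K'$. The equation determines $(\sigma_a,\nabla,s)$. This proves the first assertion.

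For the second, put $\sM=\mathcal Hom(\sigma_a,\sP_{a+1})$. Consider the complex
$$\sM\xrightarrow{(\nabla,\,s)}(\sM\otimes\Omega)\oplus(\sN\otimes\sP_{a+1})\longrightarrow\sO(D_a)$$
on the Frobenius twist of $C$. The last map is zero on the second summand. On the first it is restriction to $\sP_a$ followed by $\tr$. It is surjective.

Take the extensions of $(\sigma_a,\nabla)$ by $\sP_{a+1}$, together with a lift of $s$, whose $p$-curvature has the prescribed component from $\sP_a$ to $\sP_{a+1}$. They form an affine space over $\mathbb H^1$ of this complex, defined over $K_a(D_a)$.

We have $\mathbb H^0=0$, because $s$ generates $\sigma_a$ under $\nabla$. The $p$-curvature of $\sigma_a$ has generic corank one. So $\nabla$ on $\sM$ has generic corank at most one, and the middle cohomology sheaf of $\sM\to\sM\otimes\Omega\to\sO(D_a)$ is torsion. Since ${\rm H}^1(\sN\otimes\sP_{a+1})=0$, we get $\mathbb H^2=\mathbb H^3=0$. By Riemann--Roch,
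$$\dim\mathbb H^1=a\deg\Omega+q_{a+1}-\deg D_a.$$
Now use \eqref{deg}.
\end{proof}

Assume that $\ba$ has at most $m_0$ points. Suppose that $q_a\le2g-2$ for some $a$, and take the largest such $a$. Since $\tau_r\ge M=\deg B_r$, Lemma \ref{count} gives
$$\sum_{b\ge a}(\deg D_b-t_b)\le g.$$
A point contributes at most one to $\sum_{b\ge a}t_b$. It contributes nothing if it occurs in some $D_b$ with $b<a$. At most $m_0$ points are simple in $\sum_bD_b$. Hence $\sum_{b\ge a}\deg D_b\le2g+m_0$. By \eqref{deg}, every $q_b$ is then bounded above by a constant multiple of $p$, and so is $M$. We choose $c$ in Theorem \ref{dec} large enough to exclude this.

Thus all $q_a>2g-2$. Starting from $\tau_1\le\deg B_1$, Lemma \ref{count} now gives $t_a=\deg D_a$ for all $a$. So $\sum D_a$ is reduced and its points are algebraically independent over $k$. They are exactly the points of $\ba$. At a point $y$ where $\ba$ has multiplicity $a_y$, the multiplicities of $G_1,\dots,G_r$ are $(0,\dots,0,1,\dots,1)$, with $a_y$ ones.

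The inclusion $\sF_\ba\to\sF$ is nonzero on every weight space of $W$. It is a sum of restrictions of generalized eigenvectors, for various $\Xi$. By Proposition \ref{eig}(3) and \eqref{wr}, every weight of $W^\vee$ at $y$ is at most $(0,\dots,0,-1,\dots,-1)$ in the dominance order. So all weights of $W$ at $y$ are weights of $\bigwedge^{a_y}$. Hence
$$W=\Bigl(\bigotimes_y\textstyle\bigwedge^{a_y}\Bigr)\otimes P$$
as a representation of $\prod_y{\rm SL}_r$, for some vector space $P$.

The space $\Hom_{{\rm SL}_r}(\mathfrak{sl}_r,{\rm End}\bigwedge^a)$ is a line for $0<a<r$. So for $f\in\sO_{Z,y}$, the element $X\otimes f$ of the Lie algebra acts as $X\otimes\varphi(f)$, with $\varphi(f)\in{\rm End}(P)$. The bracket relations show that $\varphi$ is a ring homomorphism and that the homomorphisms for different $y$ commute. Because the weights are minuscule, $e_{ab}(f)$ acts as $1+E_{ab}\otimes\varphi(f)$. These matrices generate the group. Thus $P$ is a module of finite length over the local ring of $C_K^{|m|}$ at $(y_i)$, and $\sF_\ba={\rm pr}_{\sY*}(\sE\otimes P)$. This completes the proof of Theorem \ref{dec}, and with it that of Theorem \ref{main}.\qed

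\begin{thebibliography}{BMS}
\bibitem[AGP]{AGP} C. Arezzo, A. Ghigi and G. P. Pirola, \emph{Symmetries, quotients and K\"ahler--Einstein metrics}, J. reine angew. Math. 591 (2006).
\bibitem[AB]{AB} M. F. Atiyah and R. Bott, \emph{The Yang--Mills equations over Riemann surfaces}, Philos. Trans. Roy. Soc. London A 308 (1983).
\bibitem[BMS]{BMS} H. Bass, J. Milnor and J.-P. Serre, \emph{Solution of the congruence subgroup problem for $SL_n$ ($n\ge3$) and $Sp_{2n}$ ($n\ge2$)}, Publ. Math. IH\'ES 33 (1967).
\bibitem[Be]{Be} A. Beauville, \emph{Conformal blocks, fusion rules and the Verlinde formula}, Israel Math. Conf. Proc. 9 (1996).
\bibitem[BNR]{BNR} A. Beauville, M. S. Narasimhan and S. Ramanan, \emph{Spectral curves and the generalised theta divisor}, J. reine angew. Math. 398 (1989).
\bibitem[BD]{BD} A. Beilinson and V. Drinfeld, \emph{Quantization of Hitchin's integrable system and Hecke eigensheaves}, preprint.
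\bibitem[Bi]{Bi} P. Biane, \emph{Estimation asymptotique des multiplicit\'es dans les puissances tensorielles d'un $\mathfrak g$-module}, C. R. Acad. Sci. Paris 316 (1993).
\bibitem[CDS]{CDS} X. Chen, S. Donaldson and S. Sun, \emph{K\"ahler--Einstein metrics on Fano manifolds I--III}, J. Amer. Math. Soc. 28 (2015).
\bibitem[CM]{CM} A. V. Chervov and A. I. Molev, \emph{On higher-order Sugawara operators}, Int. Math. Res. Not. (2009).
\bibitem[DN]{DN} J.-M. Drezet and M. S. Narasimhan, \emph{Groupe de Picard des vari\'et\'es de modules de fibr\'es semi-stables sur les courbes alg\'ebriques}, Invent. Math. 97 (1989).
\bibitem[EFK]{EFK} P. Etingof, E. Frenkel and D. Kazhdan, \emph{Hecke operators and analytic Langlands correspondence for curves over local fields}, Duke Math. J. 172 (2023).
\bibitem[Fa]{Fa} G. Faltings, \emph{Algebraic loop groups and moduli spaces of bundles}, J. Eur. Math. Soc. 5 (2003).
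\bibitem[Fr]{Fr} E. Frenkel, \emph{Gaudin model and opers}, arXiv:math/0407524.
\bibitem[He]{He} J. Heinloth, \emph{Uniformization of $\mathcal G$-bundles}, Math. Ann. 347 (2010).
\bibitem[Ho]{Ho} Y. Hoshi, \emph{Nilpotent admissible indigenous bundles via Cartier operators in characteristic three}, Kodai Math. J. 38 (2015).
\bibitem[JP]{JP} K. Joshi and C. Pauly, \emph{Hitchin--Mochizuki morphism, opers and Frobenius-destabilized vector bundles over curves}, arXiv:0912.3602.
\bibitem[Ke]{Ke} J. J. Keller, \emph{The birational geometry of K-moduli spaces}, Ph.D. thesis.
\bibitem[KP]{KP} A. Kouvidakis and T. Pantev, \emph{The automorphism group of the moduli space of semistable vector bundles}, Math. Ann. 302 (1995).
\bibitem[LS]{LS} Y. Laszlo and C. Sorger, \emph{The line bundles on the moduli of parabolic $G$-bundles over curves and their sections}, Ann. Sci. \'Ecole Norm. Sup. 30 (1997).
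\bibitem[LM]{LM} R. Lazarsfeld and M. Musta\c t\u a, \emph{Convex bodies associated to linear series}, Ann. Sci. \'Ecole Norm. Sup. 42 (2009).
\bibitem[LXZ]{LXZ} Y. Liu, C. Xu and Z. Zhuang, \emph{Finite generation for valuations computing stability thresholds and applications to K-stability}, Ann. of Math. 196 (2022).
\bibitem[MR]{MR} V. B. Mehta and T. R. Ramadas, \emph{Moduli of vector bundles, Frobenius splitting, and invariant theory}, Ann. of Math. 144 (1996).
\bibitem[Pa]{Pa} S. Pande, \emph{A Frobenius version of Tian's alpha-invariant}, arXiv:2311.00989.
\bibitem[R2]{R2} \emph{K-stability of moduli spaces of rank-two bundles over curves}, arXiv:2612.49442.
\bibitem[SZ]{SZ} X. Sun and M. Zhou, \emph{Frobenius splitting of moduli spaces of parabolic bundles}, arXiv preprint, May 2023.
\bibitem[Ti]{Ti} G. Tian, \emph{K-stability and K\"ahler--Einstein metrics}, Comm. Pure Appl. Math. 68 (2015).
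\bibitem[Wa]{Wa} Y. Wakabayashi, \emph{Gaudin model modulo $p$, Tango structures, and dormant Miura opers}, arXiv:1905.03364.
\bibitem[XZ]{XZ} C. Xu and Z. Zhuang, \emph{Open problems in K-stability of Fano varieties}, arXiv:2601.15576.
\bibitem[Zh]{Zh} Z. Zhuang, \emph{Equivariant K-stability and optimal destabilization}, Invent. Math. 226 (2021).
\end{thebibliography}

\end{document}
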